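\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\e{{\rm e}}
\def\eps{\varepsilon}
\def\d{{\rm d}}
\def\dist{{\rm dist}}
\def\R{\mathbb{R}}
\def\G{\mathbb{G}}
\def\V{\mathbb{V}}
\def\H{{\mathcal H}}
\def\C{{\mathcal C}}
\def\F{{\mathcal F}}
\def\N{{\mathcal N}}
\def\E{{\mathcal E}}
\def\K{{\mathsf K}}
\def\M{{\mathsf M}}
\def\T{{\mathsf T}}
\def\A{{\mathfrak A}}
\def\B{{\mathfrak B}}
\def\l{\langle}
\def\r{\rangle}
\def\wto{\rightharpoonup}
\def\one{\mathbf{1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Quintic waves without structural conditions]
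{On the regularity of quintic waves and of their attractors
without structural conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that the three-dimensional wave equation
$$u_{tt}-\Delta u+\varphi(u)=0$$
with a nonlinearity of critical (quintic) growth is globally well posed
as soon as its potential is nonnegative. No Morawetz--Pohozaev condition,
monotonicity or homogeneity is required, and both systems and bounded
domains are allowed. In the whole space, the sign of the potential is
necessary and sufficient for all solutions to scatter. As an application,
the weakly damped quintic wave equation has a finite-dimensional
global attractor of optimal regularity under the growth and
dissipativity assumptions alone.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
A wave subject to friction loses energy, and its longterm dynamics is
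expected to take place on a set much smaller and smoother than the phase
space. The model problem, in a smooth bounded domain $\Omega\subset\R^3$, is
\begin{equation}
\label{DWE}
\begin{cases}
u_{tt}+\alpha u_t-\Delta u+\varphi(u)=f,\\
u_{|\partial\Omega}=0,
\end{cases}
\end{equation}
with $\alpha>0$ and $f\in L^2(\Omega)$. One asks whether \eqref{DWE}
generates a semigroup on $\H=H^1_0\times L^2$, whether this semigroup has a
{\it global attractor} (a compact invariant set attracting all bounded sets),
and whether the attractor is bounded in
$\H^1=(H^2\cap H^1_0)\times H^1_0$.
Two assumptions are natural. The {\it critical growth} condition
\begin{equation}
\label{GROW}
|\varphi(u)-\varphi(v)|\leq C|u-v|(1+|u|^4+|v|^4)
\end{equation}
makes the problem locally well posed. The {\it dissipativity} condition
\begin{equation}
\label{DISS}
\liminf_{|u|\to\infty}\frac{\varphi(u)}{u}>-\lambda_\Omega,
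\end{equation}
where $\lambda_\Omega$ is the first Dirichlet eigenvalue, makes the energy coercive.

If $\alpha u_t$ is replaced by the strong damping $-\Delta u_t$, nothing
else is needed: Conti and Pata \cite{CP} show that \eqref{GROW}-\eqref{DISS}
yield an attractor bounded in $\H^1$, along with a ball of $\H^1$ which attracts
exponentially. Their model for the difficulty of such results is
equation \eqref{DWE} itself, with a critical nonlinearity which is not monotone.
At that time critical meant cubic \cite{ACH,GP,ZEL}. Strichartz
estimates in domains \cite{BSS,BLP} have since moved the threshold to the
quintic power, and Kalantarov, Savostianov and Zelik \cite{KSZ} constructed
a regular attractor in that case (see \cite{SZ} for the
nonautonomous periodic problem). However, besides more smoothness of
$\varphi$, they require the {\it structural conditions}
\begin{equation}
\label{STRUC}
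\Phi(u)\geq cu^6-C,\qquad u\varphi(u)-4\Phi(u)\geq -C,
\end{equation}
where $\Phi$ is the primitive of $\varphi$.

These conditions are inherited from the global existence theory of the
undamped equation \cite{STR,GRI,SS,BLP}, where the concentration of energy is
ruled out by a Morawetz--Pohozaev identity. Nakanishi \cite{NAK} dispensed
with the coercivity of $\Phi$, and for radial solutions channels of energy
offer another route \cite{DR}. Still, without symmetry, all the proofs known to us
need a sign on $u\varphi(u)-\kappa\Phi(u)$ for some $\kappa\geq2$. For a nonlinearity as simple as
$$\varphi(u)=u^5\big(1+\sin\ln|u|\big),$$
which satisfies \eqref{GROW}-\eqref{DISS}, this quantity is comparable to
$-u^6$ along a sequence $u\to\infty$, whatever $\kappa>0$ is. To the best
of our knowledge, it was then not known whether solutions can blow up,
even in $\R^3$.

We show here that no structural condition is needed. Our main result
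(Theorem~\ref{MAIN}) concerns the undamped equation, or system, with an
arbitrary potential $\Phi\geq0$ of critical growth. In $\R^3$, in a
half-space and in any smooth bounded domain, every solution is global, and
its Strichartz norm is bounded in terms of its energy. In $\R^3$ this gives
a characterization (Corollary~\ref{IFF}):
$$\text{all finite-energy solutions are global and scatter}
\quad\Longleftrightarrow\quad\Phi\geq0.$$
The growth restriction cannot be relaxed in this generality: above the
quintic power, Tao \cite{TAO} found systems with a positive potential
whose solutions blow up.

\begin{remark}
We follow the compactness and rigidity scheme of Kenig and Merle
\cite{KM}, with a choice of scenarios and a Duhamel formula from infinity
in the spirit of Killip and Visan \cite{KV}. In our setting, virial identities
no longer prevent a minimal counterexample from being a localized oscillation.
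We exclude it by expanding the differences $u(\cdot+Y)-u$ at infinity,
outside a light cone. The coefficients are linear in $Y$ and bounded along the
path of the solution. This forces $u$ to be a travelling wave, which is impossible
when $\Phi\geq0$. The weight in the underlying inequality is the one of
Alexakis and Shao \cite{AS}, and taking its exponent away from a spectrum is
a classical device in elliptic unique continuation \cite{ABG}. For the pure
focusing power, the corresponding rigidity question was raised by
Duyckaerts, Kenig and Merle \cite{DKM}; see \cite{CL,LRY} and the recent
preprint \cite{CSR} for related work. Since we argue by contradiction,
our bounds are not explicit.
\end{remark}

Section~2 contains the linear tools, and Section~3 the statement of the main
theorem, which is proved in Sections~4 and~5. In Section~6 we
return to \eqref{DWE} and obtain, under
\eqref{GROW}-\eqref{DISS} only, the conclusions
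that \cite{CP} reaches for strong damping.

\section{A Weighted Inequality}

\noindent
Points of $\R^4$ are written $X=(t,x)$, functions take values in $\R^m$, and
$\square=\partial_t^2-\Delta$. We set $\l x\r=1+|x|$ and
$$\C=\{|x|>|t|\},\qquad \varrho=\sqrt{|x|^2-t^2},\qquad
[w]_a^2=\int_\C\varrho^{2a-2}|w|^2\,\d X.$$

\begin{definition}
For an integer $n\geq1$, the $n$-th {\it tail} of $w$ is
$$\T_nw=\lim_{R\to\infty}R^{n+1}w(R\,\cdot)\quad\text{in }L^2_{\rm loc}(\C),$$
if the limit exists. It is homogeneous of degree $-n-1$, and we denote by
$\|\T_nw\|$ its $L^2$-norm on $\C\cap\{1<\varrho<2\}$.
\end{definition}

\begin{lemma}
\label{TEC}
Let $a=n-\frac34$ with $n\geq1$ an integer, and let $[w]_a$ and
$[\square w]_{a+2}$ be finite. Then
\begin{equation}
\label{UNO}
\textstyle [w]_a\leq\frac4a\,[\square w]_{a+2}.
\end{equation}
If $[\square w]_{a+3}$ is finite as well, then $\T_nw$ exists and
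\begin{equation}
\label{DUE}
\|\T_nw\|+[w-\T_nw]_{a+1}\leq C_n\big([\square w]_{a+2}+[\square w]_{a+3}\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $t=\e^s\sinh\eta$ and $x=\e^s(\cosh\eta)\,\omega$ with $\omega\in\mathbb S^2$, so that
$\varrho=\e^s$ and $\d X=|x|^2\e^{2s}\d s\,\d\eta\,\d\omega$.
The functions $z=|x|w$ and $g=-\e^{2s}|x|\,\square w$ satisfy
$$z_{ss}+Bz=g,\qquad B=-\partial_\eta^2+(\cosh\eta)^{-2}\Delta_{\mathbb S^2},$$
and $[w]_a=\|\e^{as}z\|_{L^2}$, $[\square w]_{a+2}=\|\e^{as}g\|_{L^2}$.
On spherical harmonics of degree $\ell$, the operator $B$ reduces to the
P\"oschl--Teller operator $-\partial_\eta^2-\ell(\ell+1)(\cosh\eta)^{-2}$,
which is selfadjoint on $H^2(\R)$ with spectrum
$\{-k^2:1\leq k\leq\ell\}\cup[0,\infty)$ (see \cite[\S23]{LAN}).
Hence $B$ is selfadjoint on $L^2(\R\times\mathbb S^2)$, with spectrum
$\{-k^2:k\geq1\}\cup[0,\infty)$.

Let $\hat z(\zeta)=\int\e^{\zeta s}z\,\d s$, for ${\rm Re}\,\zeta=a$.
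For almost every $\zeta$, the equation shows that each spherical harmonic component of $\hat z(\zeta)$ is in
$H^2(\R)$, so that
$$\hat z=(\zeta^2+B)^{-1}\hat g.$$
Since $|\zeta^2-k^2|\geq a/4$ and $|\zeta^2+\mu^2|\geq a^2\geq a/4$ for real
$\mu$, the Plancherel theorem gives \eqref{UNO}.

Next, define $\tilde z$ by the same formula on the line ${\rm Re}\,\zeta=a+1$. Then
$\|\e^{(a+1)s}\tilde z\|_{L^2}\leq C[\square w]_{a+3}$. Let $\Pi$ be the
spectral projection of $B$ at $-n^2$. In the strip between the two lines,
$\hat g$ is holomorphic, and $(\zeta^2+B)^{-1}(I-\Pi)$ is holomorphic and bounded.
Thus $(I-\Pi)(z-\tilde z)=0$ by the Paley--Wiener theorem. On the range of
$\Pi$ the equation reads $z_{ss}-n^2z=g$, and we find
$$z-\tilde z=\e^{-ns}z_n,\qquad z_n=-\frac1{2n}\int_\R\e^{ns}\,\Pi g\,\d s.$$
As $a<n<a+1$, the norm of $z_n$ is bounded by the right-hand side of \eqref{DUE}.
So $w=w_n+\tilde w$, where $w_n=\e^{-ns}z_n/|x|$ is homogeneous of degree $-n-1$ and
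$\tilde w=\tilde z/|x|$. Finally,
$[R^{n+1}\tilde w(R\,\cdot)]_{a+1}=R^{-1/4}[\tilde w]_{a+1}\to0$, whence $w_n=\T_nw$.
\end{proof}

\begin{corollary}
\label{TAILS}
Let $[w]_{1/4}<\infty$, and assume that
$$|\square w|\leq M\l x\r^{-3}|w|+h\quad\text{in }\C,$$
where $h\in L^2(\C)$ vanishes for $|x|>M$.
\begin{itemize}
\item[(i)] If $\T_kw=0$ for $1\leq k<n$, then $\T_nw$ exists and
$$\|\T_nw\|\leq C_{n,M}\big([w]_{1/4}+\|h\|_{L^2(\C)}\big).$$
\item[(ii)] If $h=0$ and all the tails of $w$ vanish, then $w=0$ in $\C$.
\end{itemize}
\end{corollary}

\begin{proof}
Since $\varrho\leq|x|$, both $[\square w]_{a+2}$ and $[\square w]_{a+3}$ are at most
$M[w]_a+C_{a,M}\|h\|_{L^2(\C)}$. Applying \eqref{DUE} $n$ times gives (i).
In case (ii), $[w]_a$ is finite for every $a=n-\frac34$, and \eqref{UNO} becomes
$[w]_a\leq\frac{4M}a[w]_a$. It suffices to take $a>4M$.
\end{proof}

We also need a criterion for $[w]_{1/4}$ to be finite. Let
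$$\K g(X)=\frac1{4\pi}\int_{\R^3}\frac{g(t-|x-y|,y)}{|x-y|}\,\d y$$
be the retarded potential. By a {\it timelike curve} we mean a map
$\gamma:\R\to\R^3$ with $\gamma(0)=0$ and Lipschitz constant $\theta<1$. We attach to it the function
$$d(X)=1+|x-\gamma(t)|.$$
For every $X$ there is a unique $s_*\leq t$ such that, setting $y_*=\gamma(s_*)$,
$$\rho:=t-s_*=|x-y_*|.$$
With constants depending only on $\theta$,
\begin{equation}
\label{GEO}
d(s,y)\simeq\l y-y_*\r\quad\text{whenever }|s-s_*|\leq|y-y_*|.
\end{equation}
This applies to all the points $(t-|x-y|,y)$ of the backward cone from $X$.
In particular, $d(X)\simeq1+\rho$. Note also that $d\simeq\l x\r$ in $\C$.

\begin{lemma}
\label{FAR}
Let $H$ be bounded in $L^1(\R^3)$ uniformly in time. Suppose that $|H|\leq Cd^{-4}$ wherever $d$ is large
enough, and also at all points within a fixed positive distance of $\C$. If $w=\K H$ satisfies
\begin{equation}
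\label{NORAD}
\lim_{t\to+\infty}\int_{|x|>t-2}|w(t,x)|^2\,\d x=0,
\end{equation}
then $[w]_{1/4}<\infty$.
\end{lemma}

\begin{proof}
Let $H_\eps$ and $w_\eps=\K H_\eps$ be the space-time mollifications of $H$ and $w$ at a small scale $\eps$.
Then $|H_\eps|+|\partial_tH_\eps|\leq C_\eps d^{-4}$ everywhere, and
$$\mathcal R(\sigma,\omega)=\int_{\R^3}H_\eps(\sigma+\omega\cdot y,y)\,\d y$$
is continuous on $\R\times\mathbb S^2$. Take $X$ with $\rho$ large, and put
$$\omega_*=(x-y_*)/\rho,\qquad\sigma_*=s_*-\omega_*\cdot y_*=t-\omega_*\cdot x.$$
For $|y-y_*|\leq\rho^{1/3}$ we have
$$t-|x-y|=\sigma_*+\omega_*\cdot y+O(\rho^{-1/3}),\qquad
|x-y|^{-1}=\rho^{-1}+O(\rho^{-5/3}).$$
By \eqref{GEO}, the remaining $y$ contribute $O(\rho^{-4/3})$ both to $w_\eps(X)$
and to $\rho^{-1}\mathcal R(\sigma_*,\omega_*)$. Therefore, with a constant depending on $\eps$,
\begin{equation}
\label{EXP}
4\pi w_\eps(X)=\rho^{-1}\mathcal R(\sigma_*,\omega_*)+O(\rho^{-4/3}).
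\end{equation}
If $X=(\sigma+r,r\omega)$ and $r\to\infty$, then $s_*$ stays bounded and
$\omega_*=\omega+O(1/r)$. Hence $4\pi r\,w_\eps(X)\to\mathcal R(\sigma,\omega)$, and
\eqref{NORAD} together with the Fatou lemma gives $\mathcal R=0$ for $\sigma\leq0$.

For $X\in\C$ we have $s_*<0$, and so $\sigma_*\leq s_*+\theta|s_*|<0$. Thus \eqref{EXP} yields
$|w_\eps|\leq C_\eps\l x\r^{-4/3}$ in $\C$, which implies $[w_\eps]_{1/4}<\infty$. We may now use \eqref{UNO}:
$$[w_\eps]_{1/4}\leq16[H_\eps]_{9/4}\leq C\big[\l x\r^{-4}\big]_{9/4}<\infty,$$
with $C$ independent of $\eps$. Letting $\eps\to0$ completes the proof.
\end{proof}

\section{The Main Theorem}

\noindent
Fix $m\geq1$ and $L>0$. We consider nonlinearities $\varphi=\nabla\Phi:\R^m\to\R^m$ with
$\Phi(0)=0$, $\varphi(0)=0$ and
\begin{equation}
\label{LIP}
|\varphi(u)-\varphi(v)|\leq L|u-v|(|u|+|v|)^4,
\end{equation}
and we call $\F$ the class of those for which $\Phi\geq0$. The domain $D$ is
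either {\it flat}, i.e.\ $\R^3$ or $\R^3_+=\{x_3>0\}$, or smooth and bounded. The problem is
\begin{equation}
\label{NLW}
\square u+\varphi(u)=0\ \text{ in }D,\qquad u_{|\partial D}=0.
\end{equation}

\subsection*{Notation}
We write $\xi=(u,u_t)$, and
$$\H(D)=\dot H^1_0(D)\times L^2(D),\qquad Z(I)=L^5(I;L^{10}).$$
Functions on $D$ are extended by zero, unless otherwise stated. The energy is
$$E_\varphi(\xi)=\frac12\|\xi\|_\H^2+\int_D\Phi(u)\,\d x.$$
A {\it solution} has $\xi$ continuous in $\H(D)$ and $u\in Z(I)$ on compact intervals $I$.
An interval is {\it admissible} if $D$ is flat, or if its length is at most $1$.
The letter $J$ stands for a generic increasing function.

\begin{theorem}
\label{MAIN}
For every $\varphi\in\F$ and $\xi_0\in\H(D)$, problem \eqref{NLW} has a unique global
solution with $\xi(0)=\xi_0$. For every admissible interval $I$,
$$\|u\|_{Z(I)}\leq J\big(\|\xi_0\|_\H\big),$$
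where $J$ depends only on $L$, $m$ and $D$.
\end{theorem}

\begin{corollary}
\label{IFF}
Let $D=\R^3$, and let $\varphi$ be as in \eqref{LIP}. All the solutions of \eqref{NLW}
are global and asymptotic in $\H$ to free waves as $t\to\pm\infty$ if and only if $\Phi\geq0$.
\end{corollary}

\begin{proof}
If $\Phi\geq0$, then $\varphi(u)\in L^1(\R;L^2)$, which gives scattering. Conversely,
free waves tend to zero in $L^6$, so a scattering solution has nonnegative energy.
If $\Phi$ takes a negative value, there is $\psi\in C_c^\infty$ with $\int\Phi(\psi)<0$,
and $(\psi(\cdot/R),0)$ has negative energy for $R$ large.
\end{proof}

The proof of Theorem~\ref{MAIN} takes up the next two sections. It relies on the following known facts.

\smallskip
\noindent
$\diamond$ {\it Strichartz estimates} (see \cite{BSS} for bounded $D$).
If $\square v=g$ with Dirichlet conditions on an admissible interval $I\ni0$, then
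\begin{equation}
\label{STRI}
\|v\|_{L^4(I;L^{12})}+\|v\|_{Z(I)}\leq C\big(\|(v,v_t)(0)\|_\H+\|g\|_{L^1(I;L^2)}\big).
\end{equation}
If $D$ is bounded and $g=0$, the right-hand side also controls the norm of
$\partial_\nu v$ in $L^2(I\times\partial D)$ (see \cite{LLT}).

\smallskip
\noindent
$\diamond$ {\it Local theory} (cf.\ \cite{KM,KSZ}). By \eqref{LIP},
$$\|\varphi(u)-\varphi(v)\|_{L^1L^2}\leq L\|u-v\|_Z\big(\|u\|_Z+\|v\|_Z\big)^4.$$
Hence there is a unique maximal solution, with lifespan $(T_-,T_+)$, and its $Z$-norm is
infinite near a finite endpoint. It conserves energy and has finite speed of propagation.
Small data give solutions of comparably small $Z$-norm on admissible intervals.

\smallskip
\noindent
$\diamond$ {\it Stability.} Let $\square\tilde u+\varphi(\tilde u)=\tilde g$ on an admissible
interval $I\ni0$, with $\|\tilde u\|_{Z(I)}\leq M$. If
$$\eps=\|\xi_0-\tilde\xi(0)\|_\H+\|g-\tilde g\|_{L^1(I;L^2)}$$
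is small in terms of $M$, then the solution of $\square u+\varphi(u)=g$ with datum $\xi_0$ exists on $I$,
and is within $C_M\eps$ of $\tilde u$ in $Z(I)$ and in the energy norm. This follows from the previous inequality, by
cutting $I$ into pieces where $\tilde u$ is small.

\smallskip
\noindent
$\diamond$ {\it Concentration} \cite{GER}. If $u_n$ is bounded in $\dot H^1(\R^3)$ and
$\inf_n\|u_n\|_{L^6}>0$, then $\lambda_n^{1/2}u_n(x_n+\lambda_n\cdot)$ has a nonzero weak
limit point for suitable $\lambda_n>0$ and $x_n\in\R^3$.

\smallskip
The equation is not scale invariant, but the class $\F$ is. Indeed,
$\lambda^{1/2}u(\lambda t,\lambda x)$ solves \eqref{NLW} in $\lambda^{-1}D$ with the nonlinearity
$\lambda^{5/2}\varphi(\lambda^{-1/2}\cdot)\in\F$, and has the same energy and $Z$-norm as $u$.
Rescaling a solution will always include rescaling $\varphi$.
Moreover, $\F$ is compact for locally uniform convergence, and $\varphi_n\to\varphi$ implies
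$\varphi_n(u)\to\varphi(u)$ in $L^1L^2$ for $u\in Z$. Thus solutions depend continuously on the pair
$(\varphi,\xi_0)$. Finally, the interpolation
\begin{equation}
\label{INT}
\|u\|_Z^5\leq\|u\|_{L^\infty L^6}\|u\|_{L^4L^{12}}^4
\end{equation}
and \eqref{STRI} show that a solution of energy at most $E$ on an admissible interval $I$ satisfies
\begin{equation}
\label{LSIX}
\|u\|_{Z(I)}=1\quad\Rightarrow\quad\sup_{t\in I}\|u(t)\|_{L^6}\geq c_E>0.
\end{equation}

\section{Minimal Counterexamples}

\noindent
We first compare linear waves in $D$, at small scales, with linear waves in a flat domain.
Microlocal results of this kind for exterior domains can be found in \cite{GG,LL}.
Here a commutation with a Lorentz boost is enough.

Let $D_n=\lambda_n^{-1}O_n(D-x_n)$, with $x_n\in\overline D$ and $O_n$ rotations, and let $I_n\ni0$ be
intervals. We speak of a {\it frame} if
\begin{itemize}
\item[-] either $0\in\partial D_n$ for all $n$, or $\dist(0,\partial D_n)\to\infty$;
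\item[-] at some point of $\partial D_n$ closest to $0$, the outer normal is $-e_3$ (unless $D=\R^3$);
\item[-] when $D$ is bounded, $\lambda_n\to0$ and $\lambda_n|I_n|\to0$.
\end{itemize}
The domains $D_n$ converge to $D_\infty=\R^3_+$ or $D_\infty=\R^3$, respectively. Weak limits of elements of
$\H(D_n)$ lie in $\H(D_\infty)$, and each element of $\H(D_\infty)$ is a strong limit of this kind.
By scaling, the estimates of Section~3 hold on $I_n\times D_n$ with uniform constants.

\begin{lemma}
\label{LIN}
Given a frame, let $\xi^n\in\H(D_n)$ converge strongly to $\xi$, and let $g\in L^1(\R;L^2(D_\infty))$.
Let $v_n$ and $v$ solve $\square v=g$ with Dirichlet conditions in $D_n$ and $D_\infty$,
with data $\xi^n$ and $\xi$. Then $\|v_n-v\|_{Z(I_n)}\to0$.
\end{lemma}

\begin{proof}
By \eqref{STRI}, density, the Duhamel formula and dominated convergence, we may assume $g=0$ and
$\xi^n=\xi\in C_c^\infty(D_\infty)$, upon replacing $I_n$ with $I_n-I_n$. In view of \eqref{INT}, it is enough to prove
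that $v_n(t_n)-v(t_n)\to0$ in $L^6$ for any $t_n\in I_n$.

If $t_n$ is bounded, linear uniqueness gives weak convergence in $\H$, and conservation of
energy makes it strong. So let $|t_n|\to\infty$. Then $v(t_n)\to0$ in $L^6$, and we must show the same for $v_n(t_n)$.

The smooth function $z_n=t\,\partial_1v_n+x_1\partial_tv_n$ solves the wave equation in $D_n$,
with data independent of $n$. On the boundary, $z_n=t\nu_1\partial_\nu v_n$. For $|t|\leq2|t_n|$, the support of
$v_n$ lies in $|x|\leq C|t_n|$. At boundary points of this ball, $|\nu+e_3|\leq C\lambda_n|t_n|\to0$ if $D$ is
bounded, and $\nu=-e_3$ otherwise. If $\psi$ is a smooth Dirichlet wave in $D_n$, the Green formula gives
$$\frac{\d}{\d t}\int_{D_n}(\partial_tz_n\cdot\psi-z_n\cdot\psi_t)\,\d x
=-\int_{\partial D_n}t\nu_1\,\partial_\nu v_n\cdot\partial_\nu\psi.$$
We choose the data of $\psi$ at time $t$ of the form $(0,\psi_1)$, integrate between $0$ and $t$, and use
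the bound on normal derivatives. By duality,
\begin{equation}
\label{BOOST}
\sup_{|t|\leq2|t_n|}\|z_n(t)\|_{L^2}=o(|t_n|).
\end{equation}

Suppose that $v_n(t_n)\not\to0$ in $L^6$. Along a subsequence, there are $\mu_n$ and $y_n$ such that
$\mu_n^{1/2}v_n(t_n+\mu_nt,y_n+\mu_nx)$ converges weakly to some $\Psi$ with $\Psi(0)\neq0$.
The scales $\mu_n$ are bounded, because $v_n(t_n)$ is bounded in $L^2$. Hence $|y_n|\leq C|t_n|$, and we may assume
$y_{n,1}/t_n\to\beta$. The limit $\Psi$ is a finite-energy wave in $\R^3$, or a Dirichlet wave in a half-space
$\{x_3>c\}$, which we extend by odd reflection. Dividing \eqref{BOOST} by $t_n$, we get
$$\partial_1\Psi+\beta\,\partial_t\Psi=0.$$
Since $k_1\pm\beta|k|\neq0$ for almost every $k\in\R^3$, the Fourier transform shows that $\Psi=0$, a contradiction.
\end{proof}

Let $E_c=E_c(D)$ be the supremum of the levels $E$ with the following property: the solutions of energy at most $E$, with
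$\varphi\in\F$, have uniformly bounded $Z(I)$-norms. Here $I$ is any compact subinterval of the lifespan, of
length at most some $T(E)>0$ if $D$ is bounded. The local theory gives $E_c>0$, and
Theorem~\ref{MAIN} amounts to $E_c=\infty$.

If $E_c<\infty$, there is a {\it critical sequence}, namely, solutions $u_n$ with
nonlinearities $\varphi_n\in\F$ on compact intervals $I_n$, such that
$$\limsup_{n\to\infty}E_{\varphi_n}(\xi_n)\leq E_c,\qquad\|u_n\|_{Z(I_n)}\to\infty,$$
and $|I_n|\to0$ if $D$ is bounded.

\begin{lemma}
\label{PS}
Consider a critical sequence with $0\in I_n$ and $\inf_n\|u_n(0)\|_{L^6}>0$. Along a subsequence, there is a frame in
which $\varphi_n\to\varphi$ and $\xi_n(0)\wto\xi$, where
\begin{equation}
\label{DEC}
\textstyle\limsup_n\frac12\|\xi_n(0)-\xi\|_\H^2\leq E_c-E_\varphi(\xi),
\end{equation}
and the maximal solution $U$ in $D_\infty$ determined by $(\varphi,\xi)$ has infinite $Z$-norm.
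\end{lemma}

\begin{proof}
By concentration, a suitable rescaling of $\xi_n(0)$ has a weak limit $\xi\neq0$. For bounded $D$, assume for the moment
that the scales $\lambda_n$ tend to zero. After a rotation and a bounded translation, we then have a frame, and we keep the same names for the
rescaled objects. Choose $\xi^n\in\H(D_n)$ converging strongly to $\xi$, and put $r_n=\xi_n(0)-\xi^n\wto0$. The inequality
$$|\Phi_n(a+b)-\Phi_n(a)-\Phi_n(b)|\leq C\big(|a||b|^5+|a|^5|b|\big)$$
gives, as in the Brezis--Lieb lemma,
$$E_{\varphi_n}(r_n)=E_{\varphi_n}(\xi_n(0))-E_\varphi(\xi)+o(1).$$
This proves \eqref{DEC}. Since $E_\varphi(\xi)>0$, it also shows that the solutions $W_n$ in $D_n$ determined by
$(\varphi_n,r_n)$ exist on $I_n$ and are bounded in $Z(I_n)$. Any weak limit of $W_n$ is a solution in $D_\infty$ with
zero data. Hence $W_n\one_{I_n}\to0$ locally in measure, and therefore in $L^4L^8$ on compact sets.

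Suppose that $U$ has finite $Z$-norm, so that it is global. Let $U_n$ solve $\square U_n=-\varphi(U)$ in $D_n$, with datum $\xi^n$.
By Lemma~\ref{LIN}, $\|U_n-U\|_{Z(I_n)}\to0$. The function $U_n+W_n$ has the same datum as $u_n$, and it solves the same equation up to the error
$$\varphi_n(U_n+W_n)-\varphi_n(W_n)-\varphi(U).$$
Apart from terms that tend to zero in $L^1(I_n;L^2)$, this is bounded by
$$C\big(|U||W_n|^4+|U|^4|W_n|\big).$$
Approximating $U$ in $Z(\R)$ by bounded functions with compact support, we see that the latter tends to zero in
$L^1(I_n;L^2)$ as well. By stability, $u_n$ is bounded in $Z(I_n)$, which is false.

It remains to check that $\lambda_n\to0$ if $D$ is bounded. Otherwise, $\xi_n(0)$ itself has a weak limit point $\xi\neq0$
in $\H(D)$. Define $W_n$ as above, without rescaling, and let $V$ be the linear wave in $D$ with datum $\xi$. As
$\|V\|_{Z(I_n)}\to0$, the function $V+W_n$ is an approximate solution, and we reach the same contradiction.
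\end{proof}

By \eqref{LSIX}, the lemma applies to every critical sequence after a time translation. Thus the bounded case of
Theorem~\ref{MAIN} follows from the two flat ones.

Let then $D$ be flat. We set $\G=\R^3$ if $D=\R^3$, and $\G=\partial D$ if $D=\R^3_+$. In the second case, from now on we extend solutions to $\R^3$ as odd functions of $x_3$. In both cases,
$$\square u+\varphi(x,u)=0\quad\text{in }\R^3,$$
where the potential $\Phi(x,u)$ equals $\Phi(u)$ in $D$ and $\Phi(-u)$ outside $D$. This equation is invariant under
translations in $\R\times\G$, and has the same local theory. Its energy density
$e=\frac12|u_t|^2+\frac12|\nabla u|^2+\Phi(x,u)$ satisfies
\begin{equation}
\label{FLUX}
\partial_te={\rm div}(u_t\nabla u).
\end{equation}
The energy $E=\int e$ and the momentum $P=-\int u_t\nabla u\in\G$ are conserved. Moreover,
$|P|<E$ if $u\neq0$, since equality would force $u(t)$ to depend on one variable only. For $\mathcal O\subset\R^3$, we write
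$$\N(t,\mathcal O)=\|u_t(t)\|_{L^2(\mathcal O)}+\|\nabla u(t)\|_{L^2(\mathcal O)}+\|u(t)\|_{L^6(\mathcal O)}.$$

\begin{proposition}
\label{ENEMY}
Let $D$ be flat and $E_c(D)<\infty$. If $D=\R^3_+$, assume also that $E_c(\R^3)=\infty$.
Then, for some $\varphi\in\F$, there is a nonzero maximal solution of one of the following types.
\begin{itemize}
\item[(A)] It is global and, for some timelike curve $\gamma$ with values in $\G$,
$$\lim_{R\to\infty}\,\sup_{t\in\R}\,\N\big(t,\{|x-\gamma(t)|>R\}\big)=0.$$
\item[(B)] Its lifespan is $(0,\infty)$, it vanishes for $|x|>t$, and
$$\lim_{\delta\to0}\,\sup_{t>0}\,\N\big(t,\{|x|>(1-\delta)t\}\big)=0.$$
\item[(C)] Its lifespan is $(0,T)$ with $T<\infty$ and, for some $v\in\G$ with $|v|<1$, it vanishes outside
$\{|x|\leq t,\ |x-vT|\leq T-t\}$.
\end{itemize}
\end{proposition}

\begin{proof}
{\it Step 1: compactness.} In Lemma~\ref{PS} we now have $D_\infty=D$, so the frame consists of dilations and translations in $\G$.
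Since $U$ has infinite $Z$-norm, $E_\varphi(\xi)\geq E_c$. Hence, by \eqref{DEC}, the convergence is strong and $E_\varphi(\xi)=E_c$.

Call {\it minimal} a maximal solution of energy $E_c$ whose $Z$-norm is infinite both forward and backward in time.
By \eqref{LSIX}, we can place the origin of times in a critical sequence so that the lemma applies and the $Z$-norms diverge on
both sides. By stability, the limit $U$ is then minimal.

Now take any minimal solutions $u_n$ and any times $t_n$. Choose $s_n\leq t_n$ with $\|u_n(s_n)\|_{L^6}$ bounded below and
$\|u_n\|_{Z(s_n,t_n)}\leq1$. After translating $s_n$ to $0$ and rescaling, a subsequence of the data converges strongly to the datum of a minimal solution $U$.
Since $\|U\|_{Z(0,T)}>1$ for some $T<T_+$, stability shows that the rescaled $t_n$ are eventually less than $T$.
Thus the pairs $(\varphi_n,\xi_n(t_n))$ converge, up to symmetries and subsequences, to the pair of a minimal solution.

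For a minimal solution, let $\lambda(t)$ and $x(t)\in\G$ be the radius and the center of a smallest closed ball, centered
on $\G$, which carries half of $\|\xi(t)\|_\H^2$. Along a sequence converging strongly to a nonzero limit, these radii and centers are bounded, and the radius of the limit
is at most the lower limit of the radii. It follows that the pairs $(\varphi,\xi(t))$, rescaled so that the ball is the unit one, range in a
relatively compact set, whose limit points are again pairs of minimal solutions. Consequently,
\begin{equation}
\label{TIGHT}
\lim_{R\to\infty}\,\sup_t\,\N\big(t,\{|x-x(t)|>R\lambda(t)\}\big)=0,
\end{equation}
and $\lambda(t)\leq C|t-T_\pm|$, by the local theory. From \eqref{FLUX} we know that the energy outside a ball expanding at unit speed
does not increase, in either direction of time. Together with \eqref{TIGHT}, this gives
\begin{equation}
\label{SPEED}
|x(t)-x(s)|\leq|t-s|+C\big(\lambda(t)+\lambda(s)\big).
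\end{equation}

\smallskip
\noindent
{\it Step 2: some minimal solution is not global.} Reversing and translating time, we may assume $T_-=0$.
As $t\to0$, we have $\lambda(t)\to0$, and by \eqref{SPEED} the center converges to a point of $\G$, which we take as the origin.
The monotonicity of the exterior energy shows that $u=0$ for $|x|>t$. Then \eqref{FLUX} gives
\begin{equation}
\label{CM}
\int xe\,\d x=Evt,\qquad v=P/E.
\end{equation}
If $T_+=T$ is finite, the same argument applies at $T$, where \eqref{CM} forces $x(t)\to vT$. This is (C).

If $T_+=\infty$, we claim that (B) holds. Take any $t_n>0$ and $\delta_n\to0$. Along a subsequence, either
$\lambda(t_n)/t_n$ is bounded below, or it tends to zero. In the first case, the shell $(1-\delta_n)t_n<|x|\leq t_n$ has vanishing measure in
the normalized variables, and we use compactness. In the second case, \eqref{TIGHT} and \eqref{CM} give $x(t_n)/t_n\to v$,
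and we use \eqref{TIGHT} and $|v|<1$. Either way, $\N(t_n,\{|x|>(1-\delta_n)t_n\})\to0$.

\smallskip
\noindent
{\it Step 3: all minimal solutions are global.} Fix one of them. Then $\lambda(t)=o(|t|)$ as $|t|\to\infty$. Indeed, suppose that
$\lambda(t_n)\geq c|t_n|\to\infty$, and normalize at $t_n$. The limit is global, and the original time $0$ remains at bounded
distance. By continuous dependence, $\lambda(0)/\lambda(t_n)$ is bounded below, which is absurd.

We can therefore choose $t_n$ maximizing $\lambda(t)-|t|/n$ up to an error $\lambda(0)/2$. Then $\lambda(t_n)\geq\lambda(0)/2$ and
$$\lambda(t)\leq2\lambda(t_n)+|t-t_n|/n,\quad\forall t\in\R.$$
Normalizing at $t_n$ and passing to the limit, we obtain a minimal solution with $\lambda(t)\leq2$ for all $t$.

For this solution, test \eqref{FLUX} on $[s,s+T]$ with $T\Psi\big((x-x(s))/T\big)$, where $\Psi\in C_c^\infty(\R^3;\R^3)$ and
$\Psi(y)=y$ for $|y|\leq3$. By \eqref{TIGHT} and \eqref{SPEED},
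$$E\big(x(s+T)-x(s)\big)=PT+o(T)\quad\text{as }T\to\infty,$$
uniformly in $s$. Since $|P|<E$, for $T$ large the piecewise linear curve through the points $x(kT)$, $k\in\mathbb Z$, has
Lipschitz constant less than $1$. It stays at bounded distance from $x(t)$, so (A) holds after a translation.
\end{proof}

\section{A Liouville Theorem}

\noindent
The next result, applied first to $\R^3$ and then to $\R^3_+$, contradicts Proposition~\ref{ENEMY}.
It thus completes the proof of Theorem~\ref{MAIN}.

\begin{theorem}
\label{RIG}
Let $\varphi\in\F$. There is no nonzero maximal solution of type {\rm(A)}, {\rm(B)} or {\rm(C)}.
\end{theorem}

Throughout the section, $u$ is such a solution, set equal to zero outside its lifespan.
Pointwise statements are meant almost everywhere. We begin by deriving pointwise bounds. Define
$$\M g(X)=\int_{\R^3}g(t-|x-y|,y)\,\d y,\qquad
\tn{w}=\|w\|_{Z(\R)}+\big\|\M|w|^6\big\|_{L^\infty}^{1/6}.$$
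Let $\tau$ be a $1$-Lipschitz function on $\R^3$ with values in a compact part of the lifespan.
Integrating \eqref{FLUX} below its graph, and using $\Phi\geq0$, we get
$$E=\int\big(e+u_t\nabla u\cdot\nabla\tau\big)(\tau(y),y)\,\d y
\geq\frac12\int\big|\nabla[u(\tau(y),y)]\big|^2\,\d y.$$
Taking truncated cones for $\tau$, the Sobolev inequality gives
\begin{equation}
\label{CONE}
\M|u|^6\leq C.
\end{equation}
The same argument applies to free waves. Hence, by \eqref{STRI} and the Duhamel formula,
\begin{equation}
\label{KG}
\tn{\K g}\leq C\|g\|_{L^1(\R;L^2)},
\end{equation}
and solutions with small data are small in the norm $\tn{\cdot}$. Now let
$$Q_r(X)=(t-r,t+r)\times B(x,r),\qquad q(X,r)=\tn{u\one_{Q_r(X)}}.$$
Cutting off the data and using the finite speed of propagation, we find
\begin{equation}
\label{LOC}
q(X,r)\leq C\,\N\big(t,B(x,3r)\big),
\end{equation}
provided that $t$ is in the lifespan and the right-hand side is small. Lastly, for any set $Q$, the H\"older inequality gives
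\begin{equation}
\label{HOL}
\int_{|x-y|>r}\frac{(|u|^5\one_Q)(t-|x-y|,y)}{|x-y|}\,\d y
\leq Cr^{-1/2}\big\|\M(|u|^6\one_Q)\big\|_{L^\infty}^{5/6}.
\end{equation}

\begin{lemma}
\label{REP}
For $t<T_+$ we have $u=-\K\varphi(x,u)$. In particular, $|u|\leq L\,\K|u|^5$.
\end{lemma}

\begin{proof}
By \eqref{CONE}, \eqref{KG} and \eqref{HOL}, $\K|u|^5$ is locally integrable for $T_-<t<T_+$. In view of the Duhamel formula, it suffices to
show that the free wave with datum $\xi(s)$ at time $s$ tends to zero in distributions as $s\to T_-$.
In cases (B) and (C), this holds because $\xi(s)\wto0$. In case (A), split $\xi(s)$ by a cutoff at distance
$(1-\theta)|s|/4$ from $\gamma(s)$. The outer part tends to zero in $\H$. By the Huygens principle, the wave generated by the inner part
vanishes on any given compact set for $|s|$ large.
\end{proof}

\begin{lemma}
\label{EPS}
There is $\eps_0>0$ such that
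$$q(X,2r)\leq\eps_0\quad\Rightarrow\quad|u|\leq Cr^{-1/2}\ \text{ in }Q_r(X).$$
In particular, $u$ is locally bounded in $(T_-,T_+)\times\R^3$.
\end{lemma}

\begin{proof}
By scaling, let $r=1$. Fix $X'\in Q_1(X)$, and put $q_k=q(X',2^{-k})\leq\eps_0$ for $k\geq0$.
At the points of $Q_{2^{-k}}(X')$, with $k\geq1$, we split the integral defining $\K|u|^5$ as follows.
\begin{itemize}
\item[-] The region $|x-y|\leq2^{-k}$ only involves $u$ in $Q_{2^{1-k}}(X')$. By \eqref{KG}, it contributes a function of norm $\tn{\cdot}$ at most $Cq_{k-1}^5$.
\item[-] For $0\leq i\leq k-2$, the shell $2^{-i-2}<|x-y|\leq2^{-i-1}$ only involves $u$ in $Q_{2^{-i}}(X')$. By \eqref{HOL}, it contributes at most $C2^{i/2}q_i^5$ pointwise.
\item[-] The region $|x-y|>\frac12$ contributes at most $C$ pointwise.
\end{itemize}
Since $\tn{\one_{Q_{2^{-k}}}}\leq C2^{-k/2}$, the numbers $b_k=2^{k/2}q_k$ satisfy
$$b_k\leq C+C\eps_0^4\sum_{i<k}b_i.$$
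For $\eps_0$ small this gives $b_k\leq C2^{k/4}$, that is, $q_k\leq C2^{-k/4}$, uniformly in $X'$. Summing now over all the shells,
$$|u|\leq C+C\sum_{i\geq0}2^{i/2}2^{-5i/4}\leq C\quad\text{in }Q_1(X).$$
The last assertion follows from \eqref{LOC}.
\end{proof}

\begin{lemma}
\label{DECAY}
In case {\rm(A)}, $|u|\leq Cd^{-4/5}$ wherever $d$ is large enough.
\end{lemma}

\begin{proof}
By (A) and \eqref{LOC}, $q(X,d(X)/10)\leq\kappa(d(X))$ for large $d(X)$, where $\kappa$ decreases to zero.
Lemma~\ref{EPS} then gives $|u|\leq Cd^{-1/2}$ for large $d$.

Parametrize the backward cone from $X$ by $y$, and call $\Sigma_j$ the part of it where $2^j\leq d<2^{j+1}$.
By \eqref{GEO}, $\Sigma_j$ lies in $|y-y_*|\leq C2^j$. It is therefore covered by a bounded number of sets $Q_{d(X')/10}(X')$ with
$d(X')\geq2^j$. Hence, for $j$ large,
$$\int_{\Sigma_j}|u|^8\,\d y\leq C2^{-j}\kappa(2^j)^6,\qquad
\int_{\Sigma_j}\frac{\d y}{|x-y|^2}\leq\frac{C2^{3j}}{(2^j+d(X))^2},$$
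and so
\begin{equation}
\label{KATO}
\int_{\Sigma_j}\frac{|u|^4}{|x-y|}\,\d y\leq C\kappa(2^j)^3\frac{2^j}{2^j+d(X)}.
\end{equation}
For a large dyadic $R$ and $\eps>0$, let $B_\eps<\infty$ be the best constant such that
$$|u|\leq B_\eps\big(d^{-4/5}+\eps d^{-1/2}\big)\quad\text{for }d\geq R.$$
If $d(X)\geq CR$, the part of the cone where $d<R$ contributes at most $C_R/d(X)$ to $\K|u|^5(X)$, by \eqref{CONE}.
If $R\leq d(X)\leq CR$, we already know that $|u(X)|\leq C$. Moreover,
$$\sum_{j\geq0}2^{-\beta j}\frac{2^j}{2^j+d}\leq C_\beta d^{-\beta},\quad\forall\beta\in(0,1).$$
Thus Lemma~\ref{REP} and \eqref{KATO} give $B_\eps\leq C_R+C\kappa(R)^3B_\eps$.
We fix $R$ large enough to absorb the last term, and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{RIG}]
We treat the three types separately. Observe that a solution vanishing in $\C$ has zero data at $t=0$, hence is trivial.

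\smallskip
\noindent
{\it Type} (C). Move the origin to $\frac T2(1,v)$. The two tips of the support then lie outside $\overline\C$. By Lemma~\ref{EPS},
$u$ is bounded in $\C$, where it has bounded support and satisfies $|\square u|\leq C|u|$.
Corollary~\ref{TAILS}(ii) gives $u=0$.

\smallskip
\noindent
{\it Type} (B). The set $\Gamma=\{|x|>t-4\}$ contains the backward cones of its points. By (B), \eqref{LOC} and
Lemma~\ref{EPS}, there is $T_1$ such that $|u|\leq Ct^{-1/2}$ in $\Gamma\cap\{t\geq T_1\}$. For a radial $g\geq0$, the classical formula
$$\K g(X)=\frac1{2|x|}\int_{-\infty}^t\int_{||x|-t+s|}^{|x|+t-s}\sigma g(s,\sigma)\,\d\sigma\,\d s$$
holds. As $u$ vanishes for $|x|>t$, the times $s\geq T_1$ contribute at most
$$\frac C{|x|}\int_{T_1}^\infty\int_{s-4}^s\sigma s^{-5/2}\,\d\sigma\,\d s\leq\frac C{|x|}$$
to $\K|u|^5$ in $\Gamma$. By \eqref{CONE}, so do the earlier times when $|x|\geq2T_1$. Hence $|u|\leq C/|x|$ in $\Gamma$ for large $|x|$.
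Furthermore, by the Poincar\'e inequality in the radial variable and (B),
$$\int_{|x|>t-4}|u|^2\,\d x\leq C\int_{|x|>t-4}|\nabla u|^2\,\d x\to0\quad\text{as }t\to\infty.$$
Now move the origin to $(1,0)$. Near $\overline\C$, the function $u$ is locally bounded. So Lemma~\ref{FAR} applies with $\gamma=0$ and
$H=-\varphi(x,u)\one_\Gamma$, for which $\K H=u$ in $\Gamma$. We obtain $[u]_{1/4}<\infty$.
Besides, $|\square u|\leq C\l x\r^{-4}|u|$ in $\C$, and all the tails of $u$ vanish because $u=0$ for $|x|>t+1$.
Again, Corollary~\ref{TAILS}(ii) gives $u=0$.

\smallskip
\noindent
{\it Type} (A). For $Y\in\R\times\G$, consider the difference
$$w^Y=u(\cdot+Y)-u=\K\big[\varphi(x,u)-\varphi(x,u(\cdot+Y))\big].$$
By Lemmas~\ref{EPS} and~\ref{DECAY}, the source satisfies the assumptions of Lemma~\ref{FAR}. Condition \eqref{NORAD} follows from (A), upon writing
$w^Y=\int_0^1Y\cdot\nabla_{t,x}u(\cdot+\sigma Y)\,\d\sigma$. Thus, using also \eqref{LIP},
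\begin{equation}
\label{WY}
[w^Y]_{1/4}<\infty,\qquad|\square w^Y|\leq C_Y\l x\r^{-3}|w^Y|\ \text{ in }\C.
\end{equation}
We introduce the sets $\V_0=\R\times\G$ and
$$\V_n=\big\{Y\in\V_0:\T_kw^Y=0\text{ for }1\leq k\leq n\big\}.$$
By Corollary~\ref{TAILS}(i), $\T_nw^Y$ exists for every $Y\in\V_{n-1}$.

The crucial point is that these tails are bounded along the graph of $\gamma$. Precisely, for every $b>0$,
\begin{equation}
\label{KEY}
Y=(t_0,y)\in\V_{n-1},\quad|y-\gamma(t_0)|\leq b\quad\Rightarrow\quad\|\T_nw^Y\|\leq C_{n,b}.
\end{equation}
Indeed, for such $Y$ and $X\in\C$,
$$d(X+Y)\geq|x+y-\gamma(t+t_0)|\geq(1-\theta)|x|-b.$$
By Lemma~\ref{DECAY}, both $|u|$ and $|u(\cdot+Y)|$ are at most $C|x|^{-4/5}$ in $\C\cap\{|x|\geq R\}$, where
$R$ and $C$ depend on $b$ but not on $Y$. Let $W=\chi w^Y$, where the smooth cutoff $\chi(x)$ vanishes for $|x|\leq R$ and equals $1$ for $|x|\geq2R$.
Then, in $\C$,
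$$|\square W|\leq C\l x\r^{-4}+h\quad\text{and}\quad|\square W|\leq C\l x\r^{-3}|W|+h,$$
with $h=|2\nabla\chi\cdot\nabla w^Y+w^Y\Delta\chi|$. The function $h$ vanishes for $|x|>2R$, and its norm in $L^2(\C)$ is bounded in terms of $R$ and of the energy.
The first inequality and \eqref{UNO} give $[W]_{1/4}\leq C_b$. The second one and Corollary~\ref{TAILS}(i) then give \eqref{KEY}, since $W$ and $w^Y$ have the same tails.

We now prove by induction that $\V_n$ is a linear subspace, and that the graph of $\gamma$ lies within bounded distance of it.
This is clear for $n=0$. Assume it for $n-1$. We have
$$w^{Y+Y'}=w^Y(\cdot+Y')+w^{Y'},$$
and a fixed translation does not change a tail. So the map $Y\mapsto\T_nw^Y$ is additive on $\V_{n-1}$. By \eqref{KEY} it is bounded on bounded sets, hence linear,
and $\V_n$ is its kernel. Choose $Y(t)\in\V_{n-1}$ within bounded distance of $(t,\gamma(t))$.
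By \eqref{KEY}, the images of the points $Y(t)$ are bounded. As $\V_{n-1}$ is finite-dimensional, $Y(t)$ stays within bounded distance of the kernel. This closes the induction.

Let $(1,v)$ be a limit point of $(t,\gamma(t))/t$ as $t\to\infty$, so that $v\in\G$ and $|v|\leq\theta<1$. By what we have just proved, $(1,v)$ belongs to every $\V_n$.
Thus, for $Y=\sigma(1,v)$ with $\sigma\in\R$, all the tails of $w^Y$ vanish. By \eqref{WY} and Corollary~\ref{TAILS}(ii), $w^Y=0$ in $\C$.
Evaluating at $t=0$, we conclude that $u(\sigma,x)=Q(x-\sigma v)$, where $Q=u(0)\in\dot H^1\cap L^\infty$ solves the elliptic equation
$$-\Delta Q+(v\cdot\nabla)^2Q+\varphi(x,Q)=0.$$
Since $\Phi(x,\cdot)$ is invariant under dilations of $x$, the Pohozaev identity reads
$$\int\big(|\nabla Q|^2-|v\cdot\nabla Q|^2\big)\,\d x+6\int\Phi(x,Q)\,\d x=0.$$
Both terms are nonnegative and $|v|<1$. Hence $Q=0$.
\end{proof}

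\section{The Global Attractor}

\noindent
We return to the scalar equation \eqref{DWE}. Here $\|\cdot\|$ and $\l\cdot,\cdot\r$ are the norm and the inner product of $L^2(\Omega)$,
$A=-\Delta$ is the Dirichlet Laplacian, and $\dist_\H$ is the Hausdorff semidistance in $\H$.
Solutions are understood as in Section~3.

\begin{theorem}
\label{ATT}
Assume \eqref{GROW}-\eqref{DISS}. Then \eqref{DWE} generates a strongly continuous semigroup $S(t)$ on $\H$ with the following properties.
\begin{itemize}
\item[(i)] The solution with datum $\xi_0$ satisfies
$$\sup_{t\geq0}\big[\|S(t)\xi_0\|_\H+\|u\|_{L^4(t,t+1;L^{12})}\big]\leq J\big(\|\xi_0\|_\H\big).$$
\item[(ii)] There are a ball $\B_\star$ of $\H^1$ and $\delta>0$ such that, for every bounded $\B\subset\H$,
$$\dist_\H(S(t)\B,\B_\star)\leq J\big(\|\B\|_\H\big)\e^{-\delta t}.$$
\item[(iii)] $S(t)$ has a global attractor $\A$, bounded in $\H^1$ and of finite fractal dimension in $\H$.
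\end{itemize}
\end{theorem}

\begin{proof}
Changing $f$, we may assume $\varphi(0)=0$. By \eqref{DISS}, there is $\lambda\in(0,\lambda_\Omega)$ such that
$u\varphi(u)+\lambda u^2\geq0$ for large $|u|$. As in \cite{ACH,CP}, we multiply $\varphi(u)+\lambda u$ by a cutoff vanishing on a large interval, and obtain
$$\varphi(u)=\varphi_0(u)-\lambda u+\varphi_1(u).$$
Here $u\varphi_0(u)\geq0$ and $\varphi_0\in\F$ for some $L$, while $\varphi_1$ is Lipschitz with compact support.

\smallskip
\noindent
{\it Step 1: the semigroup.} Local solutions satisfy $\frac{\d}{\d t}\E(\xi)=-\alpha\|u_t\|^2$, where
$$\E(\xi)=\frac12\|\xi\|_\H^2+\int_\Omega\Phi(u)\,\d x-\l f,u\r,\qquad
c\|\xi\|_\H^2-C\leq\E(\xi)\leq C(1+\|\xi\|_\H^6).$$
Hence $\square u+\varphi_0(u)=g$, where $g=f-\alpha u_t+\lambda u-\varphi_1(u)$ is bounded in $L^2$ uniformly in time.
On intervals whose length is small in terms of $\|\xi_0\|_\H$, we compare $u$ with the solution of \eqref{NLW} with nonlinearity $\varphi_0$ and the same datum.
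Theorem~\ref{MAIN}, stability and \eqref{STRI} give global existence and (i).

By \eqref{GROW}, two solutions with difference $\bar\xi=(\bar u,\bar u_t)$ satisfy
\begin{equation}
\label{DIFF}
\|\varphi(u_1)-\varphi(u_2)\|\leq C_N\|\bar u\|+Ck_N(t)\|\bar\xi\|_\H,\qquad
k_N=\sum_{i=1}^2\big\|(|u_i|-N)_+\big\|_{L^{12}}^4,
\end{equation}
for every $N\geq0$. By (i), the Gronwall lemma and \eqref{STRI}, the solution is then a locally Lipschitz function of $\xi_0$,
with values in $C([0,T];\H)$ and in $L^4(0,T;L^{12})$. Finally, for $\eps$ small, $\Lambda=\E+\eps\l u,u_t\r$ obeys the same bounds as $\E$, and
$$\frac{\d}{\d t}\Lambda+c\|\xi\|_\H^2\leq C.$$
Thus $\Lambda$ decreases at a rate at least $1$ as long as it exceeds a fixed level. This provides a bounded absorbing set $\B_0$.

\smallskip
\noindent
{\it Step 2: asymptotic compactness.} We use a variant of the energy method \cite{BAL}. Let $\xi_n(t)$ be trajectories starting from $\B_0$
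at times tending to $-\infty$. Along a subsequence, $\xi_n(t)\wto\xi(t)$ for every $t$. By (i), the limit is a solution, so it satisfies the energy identity.
Put $\bar\xi_n=\xi_n-\xi$ and $\mathcal D_n=\E(\xi_n)-\E(\xi)$. As in Lemma~\ref{PS}, at each time,
$$\textstyle\frac12\|\bar\xi_n\|_\H^2-o(1)\leq\mathcal D_n\leq C\|\bar\xi_n\|_\H^2+o(1).$$
Subtracting the energy identities, we get
$$\mathcal D_n(t)-\mathcal D_n(0)=\alpha\int_t^0\|\partial_t\bar u_n\|^2\,\d s+o(1),\quad\forall t<0.$$
Next, multiply the equations by $u_n$ and by $u$, subtract, and apply the Fatou lemma to $u_n\varphi_0(u_n)\geq0$. This gives
$$\int_{-T}^0\|\nabla\bar u_n\|^2\,\d s\leq\int_{-T}^0\|\partial_t\bar u_n\|^2\,\d s+o(1).$$
Combining the three relations,
$$T\limsup_{n\to\infty}\|\bar\xi_n(0)\|_\H^2\leq C\limsup_{n\to\infty}\int_{-T}^0\|\bar\xi_n\|_\H^2\,\d s\leq C,$$
with $C$ independent of $T$. So $\xi_n(0)$ converges strongly, and the global attractor $\A$ exists.

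\smallskip
\noindent
{\it Step 3: differences near the attractor.} The linear damped semigroup decays like $C\e^{-2\delta t}$, for some $\delta>0$.
The solutions starting from $\A$ form a compact subset of $L^4(0,1;L^{12})$. Hence, for $N$ large,
$\int_0^1k_N\,\d t$ is as small as we wish for all data in a neighborhood of $\A$. For $t_0$ large, this neighborhood contains
$$\B_1=\textstyle\bigcup_{t\geq t_0}S(t)\B_0\supset\A,$$
which is absorbing and positively invariant. By \eqref{DIFF}, the Duhamel formula and the Gronwall lemma, any two solutions starting from $\B_1$ satisfy
\begin{equation}
\label{QS}
\|\bar\xi(t)\|_\H\leq C\e^{-\delta t}\|\bar\xi(0)\|_\H+C\int_0^t\e^{-\delta(t-s)}\|\bar u(s)\|\,\d s.
\end{equation}
This is the quasi-stability property of Chueshov and Lasiecka. Together with the Lipschitz continuity, it implies that $\A$ has finite fractal dimension
\cite[Section~3.4]{CHU}.

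\smallskip
\noindent
{\it Step 4: regularity.} Let $\xi_0\in\B_1$, fix $t\geq0$, and put $h=\e^{-\delta t}$.
We apply \eqref{QS} to $\xi(\cdot+\tau)$ and $\xi$, for which $\|\bar u\|\leq C\tau$, and find
$$\|\xi(t+\tau)-\xi(t)\|_\H\leq Ch,\quad\forall\tau\in[0,h].$$
Thus $(u(t+h)-u(t))/h$ is bounded in $H^1_0$, and lies within $Ch$ of $u_t(t)$ in $L^2$. Likewise, averaging \eqref{DWE} over $[t,t+h]$ and writing $u$ for $u(t)$,
$$Au+\varphi_0(u)=g_0+r,\qquad\|g_0\|\leq C,\quad\|r\|_{H^{-1}}\leq Ch.$$
The potential $V=\varphi_0(u)/u$ is nonnegative and belongs to $L^{3/2}$. So $u=a+b$, where $a,b\in H^1_0$ solve
$$(A+V)a=g_0,\qquad(A+V)b=r.$$
We have $\|b\|_{H^1_0}\leq Ch$, while the maximum principle gives $|a|\leq A^{-1}|g_0|\leq C$. Therefore $|Va|\leq C+C|b|^4$, and we can write $Va=g_1+g_2$ with
$$|g_1|\leq C,\qquad\|g_2\|_{H^{-1}}\leq C\|g_2\|_{L^{3/2}}\leq Ch^4.$$
It follows that $u$ is within $Ch$ in $H^1_0$ of $A^{-1}(g_0-g_1)$, which is bounded in $H^2$.
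We have shown that $\dist_\H(S(t)\B_1,\B_\star)\leq C\e^{-\delta t}$ for a closed ball $\B_\star$ of $\H^1$.
Since $\B_1$ is absorbing, (ii) follows. Since $\A$ is invariant and $\B_\star$ is closed in $\H$, we also have $\A\subset\B_\star$.
\end{proof}

\begin{remark}
The $H^2$-regularity cannot be improved for $f\in L^2(\Omega)$. Indeed, $\A$ contains the equilibria, and every
$u\in H^2\cap H^1_0$ is an equilibrium for a suitable $f$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AS} S. Alexakis, A. Shao,
{\it Global uniqueness theorems for linear and nonlinear waves},
J. Funct. Anal. {\bf 269} (2015), 3458--3499.

\bibitem{ABG} W.O. Amrein, A.M. Berthier, V. Georgescu,
{\it $L^p$-inequalities for the Laplacian and unique continuation},
Ann. Inst. Fourier {\bf 31} (1981), 153--168.

\bibitem{ACH} J. Arrieta, A.N. Carvalho, J.K. Hale,
{\it A damped hyperbolic equation with critical exponent},
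Comm. Partial Differential Equations {\bf 17} (1992), 841--866.

\bibitem{BAL} J.M. Ball,
{\it Global attractors for damped semilinear wave equations},
Discrete Contin. Dyn. Syst. {\bf 10} (2004), 31--52.

\bibitem{BSS} M.D. Blair, H.F. Smith, C.D. Sogge,
{\it Strichartz estimates for the wave equation on manifolds with boundary},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 26} (2009), 1817--1829.

\bibitem{BLP} N. Burq, G. Lebeau, F. Planchon,
{\it Global existence for energy critical waves in 3-D domains},
J. Amer. Math. Soc. {\bf 21} (2008), 831--845.

\bibitem{CHU} I. Chueshov,
{\it Dynamics of quasi-stable dissipative systems}, Springer, Cham, 2015.

\bibitem{CSR}
{\it Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences},
preprint, arXiv:2612.11685.

\bibitem{CP} M. Conti, V. Pata,
{\it On the regularity of global attractors},
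Discrete Contin. Dyn. Syst. {\bf 25} (2009), 1209--1217.

\bibitem{CL} R. C\^ote, C. Laurent,
{\it On the set of non radiative solutions for the energy critical wave equation},
arXiv:2406.14932.

\bibitem{DKM} T. Duyckaerts, C. Kenig, F. Merle,
{\it Solutions of the focusing nonradial critical wave equation with the compactness property},
Ann. Sc. Norm. Super. Pisa Cl. Sci. {\bf 15} (2016), 731--808.

\bibitem{DR} T. Duyckaerts, T. Roy,
{\it Classification of radial solutions of energy-critical wave systems},
arXiv:2505.11931.

\bibitem{GG} I. Gallagher, P. G\'erard,
{\it Profile decomposition for the wave equation outside a convex obstacle},
J. Math. Pures Appl. {\bf 80} (2001), 1--49.

\bibitem{GER} P. G\'erard,
{\it Description du d\'efaut de compacit\'e de l'injection de Sobolev},
ESAIM Control Optim. Calc. Var. {\bf 3} (1998), 213--233.

\bibitem{GP} M. Grasselli, V. Pata,
{\it Asymptotic behavior of a parabolic-hyperbolic system},
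Commun. Pure Appl. Anal. {\bf 3} (2004), 849--881.

\bibitem{GRI} M.G. Grillakis,
{\it Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity},
Ann. of Math. {\bf 132} (1990), 485--509.

\bibitem{KSZ} V. Kalantarov, A. Savostianov, S. Zelik,
{\it Attractors for damped quintic wave equations in bounded domains},
Ann. Henri Poincar\'e {\bf 17} (2016), 2555--2584.

\bibitem{KM} C.E. Kenig, F. Merle,
{\it Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation},
Acta Math. {\bf 201} (2008), 147--212.

\bibitem{KV} R. Killip, M. Visan,
{\it The defocusing energy-supercritical nonlinear wave equation in three space dimensions},
Trans. Amer. Math. Soc. {\bf 363} (2011), 3893--3934.

\bibitem{LL} D. Lafontaine, C. Laurent,
{\it On scattering and profile decomposition for critical nonlinear waves outside weakly trapping obstacles},
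arXiv:2604.15947.

\bibitem{LAN} L.D. Landau, E.M. Lifshitz,
{\it Quantum mechanics: non-relativistic theory}, Pergamon Press, Oxford, 1977.

\bibitem{LLT} I. Lasiecka, J.-L. Lions, R. Triggiani,
{\it Nonhomogeneous boundary value problems for second order hyperbolic operators},
J. Math. Pures Appl. {\bf 65} (1986), 149--192.

\bibitem{LRY} Z. Lei, X. Ren, Z. Yang,
{\it Radiation of the energy-critical wave equation with compact support},
arXiv:2202.02045.

\bibitem{NAK} K. Nakanishi,
{\it Unique global existence and asymptotic behaviour of solutions for wave equations with non-coercive critical nonlinearity},
Comm. Partial Differential Equations {\bf 24} (1999), 185--221.

\bibitem{SZ} A. Savostianov, S. Zelik,
{\it Uniform attractors for measure-driven quintic wave equations},
Russian Math. Surveys {\bf 75} (2020), 253--320.

\bibitem{SS} J. Shatah, M. Struwe,
{\it Well-posedness in the energy space for semilinear wave equations with critical growth},
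Internat. Math. Res. Notices (1994), 303--309.

\bibitem{STR} M. Struwe,
{\it Globally regular solutions to the $u^5$ Klein-Gordon equation},
Ann. Scuola Norm. Sup. Pisa Cl. Sci. {\bf 15} (1988), 495--513.

\bibitem{TAO} T. Tao,
{\it Finite-time blowup for a supercritical defocusing nonlinear wave system},
Anal. PDE {\bf 9} (2016), 1999--2030.

\bibitem{ZEL} S. Zelik,
{\it Asymptotic regularity of solutions of a nonautonomous damped wave equation with a critical growth exponent},
Commun. Pure Appl. Anal. {\bf 3} (2004), 921--934.

\end{thebibliography}

\end{document}
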